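\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\res}[1]{{\downarrow}_{#1}}
\newcommand{\ind}[1]{{\uparrow}^{#1}}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\GG}{\mathrm{G}\Gamma_c}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}

\title{Simple Modules in $2$-Blocks with Abelian Defect Groups are Algebraic}
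\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Craven conjectured that every simple module in a $2$-block with abelian defect group is algebraic, that is, its tensor powers involve only finitely many indecomposable summands. We prove this conjecture, and show that for a fixed abelian defect group the sources of these modules lie in an explicit finite set. We deduce Puig's finiteness conjecture for all abelian $2$-groups.

\section{Introduction}

Following Alperin, a module for a finite group is called \emph{algebraic} if it is a root of a non-zero integer polynomial in the Green ring; equivalently, only finitely many indecomposable modules occur as summands of its tensor powers. Craven \cite{craven} proved that in characteristic $2$ the simple modules of a group with abelian Sylow $2$-subgroups are algebraic. Craven, Eaton, Kessar and Linckelmann \cite{cekl} proved the same for blocks with Klein four defect group. Our main theorem is the common generalization conjectured in \cite{craven}.

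\begin{thma}\label{main} Let $G$ be a finite group and $K$ a field of characteristic $2$. Every simple $KG$-module lying in a block with abelian defect groups is algebraic.
\end{thma}

The analogue for odd primes is false \cite{craven}. We obtain Theorem \ref{main} from a description of sources. Let $k$ be an algebraic closure of $\F_2$. For a proper subgroup $T$ of a $2$-group $D$, write $\Omega_{D/T}$ for the kernel of the augmentation map $k[D/T]\to k$.

\begin{thma}\label{sources} Let $M$ be a simple $kG$-module in a block with abelian defect group $D$. Then every $kD$-source of $M$ is a summand of a tensor product (possibly empty) of modules of the following two kinds:
\begin{enumerate}
\item $\Omega_{D/T}$, where $D/T$ is cyclic;
\item the pullback of a simple $kH$-module along a homomorphism from $D$ onto a Sylow $2$-subgroup of $H$, where $H$ is $J_1$ or $\SL_2(2^n)$ for some $n\geq 2$.
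\end{enumerate}
For fixed $D$, only finitely many modules occur as such sources.
\end{thma}

The last sentence is Feit's finiteness conjecture on sources, restricted to $2$-blocks with abelian defect groups. (We make no claim about simple modules with abelian vertex in other blocks.) We also show, for every prime, that finiteness of sources for abelian defect groups implies finiteness of source algebras. This gives Puig's conjecture for abelian $2$-groups.

\begin{thma}\label{puig} Let $D$ be an abelian $2$-group. Up to isomorphism, only finitely many interior $D$-algebras over $k$ are source algebras of blocks with defect group $D$.
\end{thma}

Theorem \ref{puig} was known for cyclic groups and for the Klein four group; see \cite{klty} for a recent account of Puig's conjecture. The weaker conjecture of Donovan, on Morita equivalence classes, was proved for abelian $2$-groups by Eaton and Livesey \cite{el}, using the work of Eaton, Kessar, K\"ulshammer and Sambale \cite{ekks} on quasisimple groups. A proof for all defect groups has been announced in \cite{openai}. Morita equivalences need not preserve sources or algebraicity, so these results do not give ours.

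Even the Bonnaf\'e--Rouquier equivalence can change the source algebra \cite{hl}. The central step below is to compute its effect on sources, in the presence of outer automorphisms, from the local results of Bonnaf\'e, Dat and Rouquier \cite{bdr}. Our proofs use the classification of the finite simple groups, the main theorem of \cite{cekl}, and the computer calculation for $J_1$ in \cite{craven}.

\section{Preliminaries}

We write $U\mid V$ if $U$ is isomorphic to a summand of $V$. Algebraic modules are closed under sums, summands, tensor products, restriction, inflation and induction \cite[Section II.5]{feit}.

For an abelian $2$-group $D$, let $\mc A(D)$ be the set of isomorphism classes of indecomposable summands of the tensor products in Theorem \ref{sources}. It is invariant under $\Aut(D)$.

\begin{lem}\label{finite} The set $\mc A(D)$ is finite, and its members are algebraic.
\end{lem}
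\begin{proof} There are finitely many modules of kinds (i) and (ii). Those of kind (i) are algebraic because a cyclic group has finite representation type, and those of kind (ii) are algebraic by \cite{alperin} and \cite{craven}. Hence their direct sum is algebraic.
\end{proof}

Call a $kD$-module \emph{admissible} if all of its indecomposable summands with vertex $D$ lie in $\mc A(D)$. Summands, tensor products and inflations of admissible modules are admissible. By Kn\"orr's theorem \cite{knorr}, a simple module $M$ in a block with abelian defect group $D$ has vertex $D$. Its $kD$-sources are the indecomposable summands of $M\res D$ with vertex $D$, so Theorem \ref{sources} says that $M\res D$ is admissible. The restriction of $M$ to an abelian $2$-subgroup properly containing $D$ is admissible for trivial reasons.

Our reference for block theory is \cite{lbook}. The next lemma is known; for part (iii) compare Murai \cite{murai}.

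\begin{lem}\label{defects} Let $M$ be a simple $kG$-module in a block $B$ with defect group $D$, and let $N\trianglelefteq G$.
\begin{enumerate}
\item If $B$ covers a $G$-stable block $b$ of $N$, and $D\cap N\leq R\leq D$, then the unique block of $NR$ covering $b$ has defect group $R$.
\item If $M=M'\ind G$ for a module $M'$ of a subgroup $I$, then the defect groups of the block of $M'$ are conjugate in $G$ to subgroups of $D$.
\item If $M=U\otimes W$, where $U\res N$ is simple and $W$ is a $k(G/N)$-module, then the block of $G/N$ containing $W$ has a defect group inside $DN/N$.
\end{enumerate}
\end{lem}
\begin{proof} (i) The block in question has identity $1_b$. As $\Br_R(1_b)\neq 0$, it has a defect group $R_1\geq R$. Both $R_1\cap N$ and $D\cap N$ are defect groups of $b$, so $R_1=R$.

(ii) An element of $Z(kG)$ acts on $M$ by the scalar by which its truncation to $kI$ acts on $M'$. Hence the block of $M'$ induces to $B$ in the sense of Brauer, which gives the claim.

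(iii) The functor $U\otimes-$ from $k(G/N)$-modules to $kG$-modules is exact and fully faithful, with left inverse $\Hom_N(U,-)$. It therefore preserves non-split extensions, and sends every module $W'$ in the block of $W$ into $B$. Thus $U\otimes W'$ is a summand of $U\otimes(W'\res{ND}\ind G)$. Applying $\Hom_N(U,-)$ shows that every such $W'$ is relatively $DN/N$-projective.
\end{proof}

The following facts on source algebras, and Lemma \ref{local}, hold over any algebraically closed field of characteristic $\ell>0$. Let $A=ikGi$ be a source algebra of a block with abelian defect group $D$, and let $E\leq\Aut(D)$ be the inertial quotient, an $\ell'$-group. Then (see \cite[Sections 6.4 and 8.7]{lbook}):
\begin{itemize}
\item[(S1)] $A$ is symmetric and indecomposable, $A^D$ is local, and the multiplication map $A\otimes_{kD}A\to A$ splits as a map of $(A,A)$-bimodules.
\item[(S2)] $A$ has a basis $\mc B$ permuted freely by $D$ on each side. The stabilizer in $D\times D$ of an element of $\mc B$ has the form $\{(\varphi(u),u):u\in R\}$, with $R\leq D$ and $\varphi\in E$. Every $\varphi\in E$ is induced by conjugation by a unit of $A$.
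\end{itemize}
We write $A(T)$ for the Brauer quotient at $T$, and use the same notation for modules and complexes.

\begin{lem}\label{local} For $T\leq D$, the algebra $A(T)\otimes_{kT}k$ is a source algebra of a block of $C_G(T)/T$ with defect group $D/T$. Its dimension is $\dim A(T)/|T|$.
\end{lem}
\begin{proof} The set $\mc B^T$ of elements of $\mc B$ commuting with $T$ gives a basis of $A(T)$, and $\mc B^T/T$ gives a basis of $\bar A=A(T)\otimes_{kT}k$. Suppose that $uxu^{-1}=tx$, with $x\in\mc B^T$, $u\in D$ and $t\in T$. By (S2), some $\varphi\in E$ centralizes $T$ and satisfies $\varphi(u)=t^{-1}u$. As $\varphi$ has order prime to $\ell$, we get $t=1$. So $\mc B^T\to\mc B^T/T$ preserves stabilizers for the conjugation action of $D$, and both maps $A^D\to A(T)^D\to\bar A^D$ are surjective. In particular $A(T)^D$ and $\bar A^D$ are local.

Now $\Br_T(i)$ lies in a block of $C_G(T)$ with defect group $D$, so its image $j$ modulo $T$ lies in a block with defect group $D/T$. We have $\bar A=jk(C_G(T)/T)j$, so $j$ is primitive among the $D$-fixed points. Finally $\Br_{D/T}(j)\neq0$, since $D$ fixes a basis element.
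\end{proof}

We need three results on blocks and endo-permutation modules. First, by Puig \cite{pnil}, a nilpotent block with defect group $D$ has a unique simple module. A source $V$ of this module is endo-permutation, and $\End_k(V)\otimes kD$ is a source algebra of the block.

Second, by Dade \cite{dade}, the Dade group of an abelian $2$-group $D$ is generated by the classes $[\Omega_{D/T}]$. Such a class has order at most $2$ if $D/T$ is cyclic, and infinite order otherwise. Deflation to $D/T$, which is given by $\End_k(V)\mapsto\End_k(V)(T)$, sends $[\Omega_{D/T'}]$ to $[\Omega_{D/T'}]$ if $T\leq T'$, and to zero otherwise. The third result is the following.

\begin{thm}[Craven--Eaton--Kessar--Linckelmann \cite{cekl}]\label{v4} A source algebra of a block with defect group $V_4$ is isomorphic to $kV_4$, to $kA_4$, or to the principal block of $kA_5$.
\end{thm}

Since $A_5\cong\SL_2(4)$, and $2$-blocks with cyclic defect group are nilpotent, these results give the first cases of our theorem.

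\begin{cor}\label{small} Theorem \ref{sources} holds if $|D|\leq4$.
\end{cor}

They also deal with certain extensions of arbitrarily large defect.

\begin{prop}\label{nilp} Let $M$ be a simple $kG$-module in a block $B$ with abelian defect group $D$. Suppose that $G=ND$ with $N\trianglelefteq G$, that $B$ covers a $G$-stable nilpotent block $b$ of $N$, and that $D\cap N$ is elementary abelian of order at most $4$. Then $M\res D$ is admissible.
\end{prop}
\begin{proof} A block covering a nilpotent block of a normal subgroup of $2$-power index is nilpotent. So a source $V$ of $M$ is endo-permutation, say $[V]=\sum_{T<D}n_T[\Omega_{D/T}]$. It suffices to show that $n_T=0$ whenever $D/T$ is non-cyclic. Suppose not, and take $T$ maximal with $D/T$ non-cyclic and $n_T\neq0$. By the hypothesis on $D\cap N$, there is a subgroup $R$ with $(D\cap N)T\leq R\leq D$ and $R/T\cong V_4$.

The block of $NR$ covering $b$ is nilpotent with defect group $R$, by Lemma \ref{defects}(i). Its simple module is $M\res{NR}$, which has a source $V'$ in the class of $V\res R$. Write $\End_k(V')(T)=\End_k(V'')$. By Lemma \ref{local}, $\End_k(V'')\otimes k(R/T)$ is a source algebra with defect group $V_4$. It has only one simple module, so $V''=k$ by Theorem \ref{v4}. On the other hand, $[V'']$ is obtained from $[V]$ by deflating to $D/T$ and restricting to $R/T$. The maximality of $T$ gives $2[V'']=2n_T[\Omega_{R/T}]\neq0$, a contradiction.
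\end{proof}

Finally, let $c(G)$ be the product of the orders of the non-abelian composition factors of $G$. This does not increase on passing to a subgroup or a quotient.

\section{Simple Groups}\label{simple}

In this section we consider the following situation, to which Section \ref{induction} reduces Theorem \ref{sources}.
\begin{itemize}
\item[$(*)$] $M$ is a faithful simple $kG$-module in a block with abelian defect group $D$. We have $G=XD$ for a quasisimple normal subgroup $X$, the group $C_G(X)=Z(X)=Z(G)$ is cyclic of odd order, and $M\res X$ is simple. Theorem \ref{sources} holds for all groups $G'$ with $c(G')<c(G)$.
\end{itemize}
We show that $M\res D$ is admissible. Let $b$ be the block of $M\res X$; it has defect group $D_0=D\cap X$. By Corollary \ref{small} and Proposition \ref{nilp}, we may assume that
\[ |D|\geq8\qquad\text{and}\qquad|D_0|\geq4.\]
We regard $A_5$, $A_6$, $G_2(2)'$ and ${}^2G_2(3)'$ as $\SL_2(4)$, $\PSL_2(9)$, $\PSU_3(3)$ and $\SL_2(8)$.

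If $X=A_n$ with $n\geq7$, then $G$ is $A_n$ or $S_n$, and $D$ is a Sylow $2$-subgroup of $A_{2w}$ or $S_{2w}$ for some $w$. This is never abelian of order at least $8$.

Next let $X$ be a sporadic simple group, the Tits group, or a triple cover of a sporadic group or of one of $A_6$, $A_7$, $\PSU_4(3)$, $\Omega_7(3)$, $G_2(3)$. This list includes all exceptional covers with cyclic centre of odd order. The $2$-blocks of these groups are known (see \cite{landrock}, the character tables in \cite{atlas}, and \cite[Section 6]{ekks}). We use two facts about the faithful ones with abelian defect group $D_0$.
\begin{enumerate}
\item If $|D_0|=4$ and $X$ has an outer automorphism of order $2$ centralizing $Z(X)$, then $X$ is $M_{12}$, $J_2$, $HS$ or $Fi_{24}'$, and the covering block of $X.2$ has defect group $D_8$.
\item If $|D_0|>4$, then $b$ is the principal block of $J_1$, or the block of $Co_3$ with elementary abelian defect group of order $8$.
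\end{enumerate}
Fact (i) excludes $|D_0|=4$. In (ii) we have $G=X$, as there are no outer automorphisms. For $J_1$ there is nothing to prove. The block of $Co_3$ is Puig equivalent to the principal block of ${}^2G_2(3)=\SL_2(8)\rtimes C_3$, by Koshitani, M\"uller and Noeske \cite{kmn}. So its simple modules have the same sources as simple modules for $\SL_2(8)$, as required.

If $X={}^2G_2(q)$ with $q\geq27$, then $\Out(X)$ has odd order. So $G=X$, and $b$ is the principal block, the only block of maximal defect. By Landrock and Michler \cite{lm}, the Green correspondents of its simple modules are those occurring for $q=3$, and we conclude as for $Co_3$. (This is the argument of \cite{craven}.)

In all remaining cases $X$ is a central quotient of $\mb X^F$, where $\mb X$ is simple and simply connected in characteristic $p$, and $F$ is a Steinberg endomorphism. If $p=2$, every block has defect zero or maximal defect \cite{humphreys}. Hence $X$ has abelian Sylow $2$-subgroups, and $X=\SL_2(2^n)$. A non-trivial field automorphism acts non-trivially on the upper unitriangular subgroup, so $G=X$, and $M\res D$ is admissible by definition.

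So let $p$ be odd, with $F$ a Frobenius endomorphism over $\F_q$. The block of $\mb X^F$ dominating $b$ lies in the Brou\'e--Michel series of a semisimple element $s$ of odd order in the dual group. We call $s$ and $b$ \emph{isolated} if $C^\circ_{\mb X^*}(s)$ is semisimple.

Suppose that $b$ is isolated. If $s\neq1$ then $\mb X$ has exceptional type, and the defect groups are non-abelian, even modulo the centre, by \cite{km} and, for $G_2$, \cite{hs}. So $b$ is unipotent. By Enguehard \cite{enguehard}, a unipotent $2$-block whose defect group modulo the centre is non-trivial and abelian is either the principal block in type $A_1$ or one of two non-principal blocks in type $E_7$. (See also \cite[Section 5]{ekks} and \cite[Section 5.3]{macgregor}.) In these cases the defect groups are dihedral, of order $\frac12(q^2-1)_2$ in the simple group and $(q^2-1)_2$ in the adjoint group. Hence $D_0\cong V_4$ and $q\equiv\pm3\pmod 8$. In particular $q$ is not a square, so $G$ is the simple or the adjoint group. Then $D$ is $V_4$ or $D_8$, contrary to our assumptions. Thus $b$ is not isolated.

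Suppose now that $X=G_2(3^a)$ and that some $x\in D$ induces an \emph{exceptional} automorphism, that is, one which is not a product of inner and field automorphisms. As $s\neq1$ has order prime to $6$, its centralizer is a proper Levi subgroup. By \cite[Theorem 1.1]{bdr}, $b$ has the same local structure as the principal block of a torus, of $\mathrm{GL}_2(q)$, or of $\mathrm{GU}_2(q)$. The last two have non-abelian Sylow $2$-subgroups, so $b$ is nilpotent and $D_0$ has rank at most $2$. The centralizer in $\mb X$ of an element of order $4$ has root system $A_1$, either long or short. Since $x$ interchanges root lengths, it centralizes no element of order $4$ in $X$. So $D_0\cong V_4$, and Proposition \ref{nilp} applies.

The last case needs geometry, and its proof occupies Sections \ref{dl} and \ref{nonisolated}.

\begin{prop}\label{lie} Assume $(*)$, with $X$ a central quotient of $\mb X^F$, where $p$ is odd and $F$ is a Frobenius endomorphism. If $b$ is not isolated, and no element of $D$ induces an exceptional automorphism of $G_2(3^a)$, then $M\res D$ is admissible.
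\end{prop}

Together with the discussion above, this yields the result of this section.

\begin{thm}\label{simplemain} If $(*)$ holds, then $M\res D$ is admissible.
\end{thm}

\section{The Induction}\label{induction}

\begin{proof}[Proof of Theorem \ref{sources}] The finiteness statement follows from the rest by Lemma \ref{finite}. Choose $G$, $M$ and $D$ such that $M\res D$ is not admissible, with the triple $(c(G),|G:Z(G)|,|G|)$ lexicographically minimal. The theorem then holds for all proper subgroups and proper quotients of $G$.

Lemma \ref{defects}(iii), with $U=k$, shows that $M$ is faithful. So $O_2(G)=1$, and $Z=Z(G)$ is cyclic of odd order. If $M$ were induced from a module $M'$ for a proper subgroup, then $M'$ would share a vertex and a source with $M$, and would be a smaller counterexample by Lemma \ref{defects}(ii). Hence $M$ restricts homogeneously to every normal subgroup.

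As $D\neq1$, we have $G\neq Z$. Let $N/Z$ be a minimal normal subgroup of $G/Z$. By Clifford theory there is a central extension $\tilde G$ of $G$ by a group of odd order, pulled back from $G/N$, such that $M=U\otimes W$ as a $k\tilde G$-module. Here $U\res N$ is simple and $W$ is a simple $k(\tilde G/N)$-module. The extension splits over $ND$, and $D$ is a defect group of the block of $\tilde G$ containing $M$. We have $c(\tilde G/N)\leq c(G)$, and the centre of $\tilde G/N$ has index at most $|G:N|<|G:Z|$. So $W\res D$ is admissible, by Lemma \ref{defects}(iii) and minimality. Therefore $U\res D$ is not admissible. But $U\res{ND}$ is simple, and lies in a block with defect group $D$ by Lemma \ref{defects}(i). Hence $G=ND$.

Proposition \ref{nilp} now gives $D\cap N\neq1$, so $N/Z$ has even order. It is not a $2$-group, since $O_2(G)=1$. Thus $N$ is a central product $ZX_1\cdots X_t$, where the $X_j$ are quasisimple with centres of odd order, and are permuted transitively by $D$. The defect group $D\cap N$ is the direct product of the groups $D\cap X_j$. One of these is non-trivial, and it is centralized by $D$, so $D$ normalizes that $X_j$. Hence $t=1$; write $X=X_1$.

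Since $G=ZXD$, the module $M\res{XD}$ is simple, so $G=XD$ by Lemma \ref{defects}(i) and minimality. As $M\res X$ is homogeneous and $G/X$ is a $2$-group, $M\res X$ is simple. Finally $C_G(X)/Z(X)$ is a $2$-group, so $C_G(X)$ is nilpotent, and $O_2(G)=1$ forces $C_G(X)=Z(X)=Z$. Thus $(*)$ holds, and Theorem \ref{simplemain} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Over $k$, the source of the module is algebraic by Theorem \ref{sources} and Lemma \ref{finite}, and hence so is the module. For general $K$, a simple module becomes, over an algebraic closure of $K$, a direct sum of simple modules that are defined over $k$ and lie in blocks with the same defect groups. Extension of scalars is injective on Green rings by the Noether--Deuring theorem, and the result follows.
\end{proof}

\section{Deligne--Lusztig Induction}\label{dl}

Algebraic groups are written in bold type, and are defined in odd characteristic $p$ with a Frobenius endomorphism $F$. The same letter in ordinary type denotes the group of $F$-fixed points. Let $\mb H$ be connected and reductive, and let $\mb L\mb U$ be a parabolic subgroup with unipotent radical $\mb U$ and $F$-stable Levi complement $\mb L$. The variety
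\[ \mb Y^{\mb H}_{\mb U}=\{g\mb U\in\mb H/\mb U:g^{-1}F(g)\in\mb U\,F(\mb U)\}\]
has dimension $\dim\mb U-\dim(\mb U\cap F(\mb U))$, and carries a left action of $H$ and a right action of $L$. The same definition for a disconnected group $\hat{\mb H}$ with identity component $\mb H$ gives $\hat H\times_H\mb Y^{\mb H}_{\mb U}$.

For semisimple $s\in L^*$ of odd order, let $e_s^L$ be the Brou\'e--Michel central idempotent of $kL$. Let $e(\mb H,\mb L)$ be the sum of the distinct $e_s^L$ with $C^\circ_{\mb H^*}(s)\leq\mb L^*$. Suppose that $s$ corresponds to the pair $(\mb T,\theta)$, and view $\theta$ as a character of the cocharacter lattice of $\mb T$ through the norm map. The condition on $s$ then says that every coroot of $\mb H$ in $\ker\theta$ is a coroot of $\mb L$. We call such pairs \emph{regular}.

\begin{thm}[Bonnaf\'e--Rouquier {\cite[Section 11]{br}}]\label{brthm} The cohomology $H^*_c(\mb Y^{\mb H}_{\mb U},k)e(\mb H,\mb L)$ is concentrated in degree $d=\dim\mb Y^{\mb H}_{\mb U}$. If $C_{\mb H^*}(s)\leq\mb L^*$, then $H^d_c(\mb Y^{\mb H}_{\mb U},k)e_s^L$ induces a Morita equivalence between $kLe_s^L$ and $kHe_s^H$.
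\end{thm}

For a quasi-projective variety $\mb Y$ with an action of a finite group, Rickard \cite{rickard} constructed a bounded complex $\GG(\mb Y)$ of $2$-permutation modules with cohomology $H^*_c(\mb Y,k)$. It is the reduction of a similar complex over $\Z_2$. For a $2$-subgroup $R$, its Brauer quotient $\GG(\mb Y)(R)$ is homotopy equivalent to $\GG(\mb Y^R)$.

Let $R$ be a finite $2$-group of automorphisms of $\mb H$, commuting with $F$ and normalizing $\mb L$ and $\mb U$. Write $\mb H_R=C^\circ_{\mb H}(R)$, and similarly for other groups. By \cite[Section 3]{bdr}, $\mb H_R$ is reductive, $\mb L_R\mb U_R$ is a Levi decomposition of a parabolic subgroup of it, and
\begin{equation}\label{fixed} (\mb Y^{\mb H}_{\mb U})^R=\mb Y^{C_{\mb H}(R)}_{\mb U_R};\end{equation}
the same holds with a disconnected group in place of $\mb H$. The next lemma comes from \cite[Section 4]{bdr}. We include a proof, as it is essential for us that $R$ need not be inner.

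\begin{lem}\label{regular} We have $\Br_R(e(\mb H,\mb L))=\Br_R(e(\mb H,\mb L))\,e(\mb H_R,\mb L_R)$.
\end{lem}
\begin{proof} By induction along a normal series of $R$, we may assume that $R=\langle\sigma\rangle$. Put $e=e(\mb H,\mb L)$, $f=\Br_R(e)$ and $f'=e(\mb H_R,\mb L_R)$.

Let $(\mb S,\eta)$ be a pair in $\mb L_R$, with $\eta$ of odd order, that is not regular for $\mb H_R$. By \cite[Th\'eor\`eme 1.8]{dm}, $\mb T=C_{\mb L}(\mb S)$ is a maximal torus, it lies in a $\sigma$-stable Borel subgroup $\mb T\mb V$ of $\mb L$, and $\mb T_R=\mb S$. As $C_{\mb T}(\sigma)/\mb S$ is a $2$-group, $\eta$ has a unique $\sigma$-stable extension $\theta$ to $T$ of odd order. A coroot of $\mb H_R$ outside $\mb L_R$ is once or twice the sum of a $\sigma$-orbit of coroots of $\mb H$ outside $\mb L$ (see \cite[Section 4]{bdr}). These orbits have $2$-power length and $\theta$ has odd order, so $(\mb T,\theta)$ is not regular.

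Let $e_\theta$ and $e_\eta$ be the block idempotents of $kT$ and $kS$ belonging to $\theta$ and $\eta$. By the last paragraph, the lift of $e\,\GG(\mb Y^{\mb L}_{\mb V})e_\theta$ becomes acyclic over a field of characteristic zero, so its Lefschetz character on $L\rtimes R$ vanishes. For $x\in C_L(\sigma)$ of odd order, the trace of $x\sigma$ on a $2$-permutation lattice is the value at $x$ of the Brauer character of its Brauer quotient at $R$. By (\ref{fixed}), $f$ therefore annihilates the virtual Brauer character $\chi_{\mb S,\eta}$ of $C_L(\sigma)$ afforded by $(\GG(\mb Y^{\mb L_R}_{\mb V_R})e_\eta)\ind{C_L(\sigma)}$.

The regular character of $L_R$ is a rational combination of Deligne--Lusztig inductions of regular characters of tori. So the Brauer character of $kC_L(\sigma)(1-f')$ is a rational combination of the $\chi_{\mb S,\eta}$ with $(\mb S,\eta)$ not regular. Hence $f(1-f')=0$.
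\end{proof}

We also need a criterion due to Bouc \cite{bouc}.

\begin{lem}\label{split} Let $C$ be a bounded complex of $2$-permutation $kG$-modules. If $C(R)$ has cohomology only in degree $0$ for every $2$-subgroup $R$, then $H^0(C)$ is a $2$-permutation module, homotopy equivalent to $C$.
\end{lem}
\begin{proof} Suppose that the top non-zero term has degree $n>0$. The map $C^{n-1}\to C^n$ is surjective on all Brauer quotients. By induction on $|R|$, using relative traces, it is surjective on $R$-fixed points for all $2$-subgroups $R$. Since $C^n$ is a summand of a sum of modules $k[G/R]$, the map splits, and we may remove a contractible summand. Negative degrees are treated by duality.
\end{proof}

We can now follow sources through the equivalence of Theorem \ref{brthm}. The argument uses Rickard's endo-split resolutions \cite{splendid}, and the relation between dimension functions and the Dade group found in \cite{by}.

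\begin{prop}\label{transfer} Let $\hat{\mb H}=\mb HP$ be an algebraic group with identity component $\mb H$, where $P$ is a $2$-subgroup of $\hat H$. Suppose that $C_{\mb H^*}(s)\leq\mb L^*$, and that $P$ normalizes $\mb L$ and $\mb U$ and fixes $e_s^L$. Put $\hat L=LP$, and let $M$ be a simple module in a block $B$ of $k\hat He_s^H$.
\begin{enumerate}
\item There are a block $B'$ of $k\hat L$, a common defect group $Q$ of $B$ and $B'$, a simple $B'$-module $M'$ and a $kQ$-module $V$, such that $M\mid(V\otimes M'\res Q)\ind{\hat H}$.
\item If $O\trianglelefteq Q$ centralizes $\mb H$ and $Q/O$ is abelian, then $V$ may be taken to be a tensor product of modules $\Omega_{Q/T}$ with $O\leq T$ and $Q/T$ cyclic.
\end{enumerate}
\end{prop}
\begin{proof} Put $\mb Y=\mb Y^{\hat{\mb H}}_{\mb U}$. The diagonal subgroup $\Delta P$ acts on $\mb Y^{\mb H}_{\mb U}$, so the bimodule of Theorem \ref{brthm} extends to $(H\times L)\Delta P$. By Marcus's theorem \cite{marcus}, the induced bimodule $H^d_c(\mb Y,k)e_s^L$ gives a Morita equivalence between $k\hat Le_s^L$ and $k\hat He_s^H$. Let $B'$ and $M'$ correspond to $B$ and $M$. Put $C=\GG(\mb Y)1_{B'}$ and $\mc M=H^d(C)$. Then $\mc M$ is an indecomposable $k(\hat H\times\hat L)$-module, and $M=\mc M\otimes_{k\hat L}M'$.

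For a $2$-subgroup $R$ of $\hat L$, the complex $C(\Delta R)$ is homotopy equivalent to $\GG(\mb Y^{\Delta R})\Br_R(1_{B'})$. By (\ref{fixed}), $\mb Y^{\Delta R}$ is, as a right $L_R$-variety, a disjoint union of copies of $\mb Y^{\mb H_R}_{\mb U_R}$. So Lemma \ref{regular} and Theorem \ref{brthm} show that $C(\Delta R)$ has cohomology only in degree
\[ d(R)=\dim\mb U_R-\dim(\mb U\cap F(\mb U))_R=\dim\mathfrak v^R,\qquad\text{where }\mathfrak v=\Lie\mb U/\Lie(\mb U\cap F(\mb U)).\]
The second equality holds because $|R|$ is prime to $p$.

A $2$-subgroup of $\hat H\times\hat L$ with a fixed point on $\mb Y$ is conjugate to some $\Delta R$ \cite[Section 3]{bdr}, so all other Brauer quotients of $C$ are acyclic. Brauer quotients of $2$-permutation modules commute with tensor products and duals. Hence Lemma \ref{split} applies to $C\otimes_kC^*$, and shows that $\mc M\otimes_k\mc M^*$ is a $2$-permutation module whose indecomposable summands have diagonal vertices. Since $\mc M\mid\mc M\otimes_k\mc M^*\otimes_k\mc M$, the module $\mc M$ has a vertex $\Delta Q$ with $Q\leq\hat L$.

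For $T\leq Q$, let $\omega_T(R)$ be $1$ if $R$ is conjugate in $Q$ to a subgroup of $T$, and $0$ otherwise. By unitriangularity we can write $d(R)=\sum_Ta_T\omega_T(R)$ for all $R\leq Q$, with integers $a_T$. For $T<Q$ let $E_T$ be the complex $k[Q/T]\to k$ in degrees $-1$ and $0$, and let $E_Q$ be $k$ in degree $-1$. Then $E_T(R)$ has cohomology only in degree $-\omega_T(R)$. Put $E=\bigotimes_TE_T^{\otimes a_T}$, with negative powers interpreted as duals. Let $V$ be the dual of its cohomology, so that
\[ V^*=\bigotimes_{T<Q}\Omega_{Q/T}^{\otimes a_T}.\]
Lemma \ref{split} applies to $C\res{\Delta Q}\otimes E$, so $\mc M\res{\Delta Q}\otimes V^*$ is a permutation module. As $\dim V$ is odd, $k\mid V^*\otimes V$. Hence $\mc M\res{\Delta Q}$ is a summand of the tensor product of $V$ with a permutation module, and a source of $\mc M$ is a summand of $V$. It follows that
\[ \mc M\otimes_{k\hat L}W\ \big|\ (V\otimes W\res Q)\ind{\hat H}\]
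for every $B'$-module $W$. In particular every $B$-module is relatively $Q$-projective, so $Q$ contains a defect group $D_B$ of $B$. Since $\mc M$ is relatively $(D_B\times\hat L)$-projective, $Q=D_B$. The same argument with $\mc M^*$ shows that $Q$ is a defect group of $B'$. This proves (i).

In (ii), $\mathfrak v$ is a sum of one-dimensional representations of $Q/O$, with kernels $T_1,\dots,T_d$ in $Q$, say. Each $Q/T_j$ is cyclic, and $d(R)=\sum_j\omega_{T_j}(R)$. We use this expression to define $E$, and note that $\Omega_{Q/T}$ is self-dual when $Q/T$ is cyclic.
\end{proof}

\section{Non-Isolated Blocks}\label{nonisolated}

To apply Proposition \ref{transfer} we need a proper parabolic subgroup that is stable under a given $2$-group of automorphisms. The next lemma will provide it. If $\Sigma$ is a root system and $\theta$ is a character of $\Z\Sigma$, write $\Sigma_\theta=\Sigma\cap\ker\theta$.

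\begin{lem}\label{roots} Let $\theta$ have odd order, and suppose that $\Q\Sigma_\theta$ contains no irreducible component of $\Sigma\neq\emptyset$. Let $P$ be a $2$-group acting on $\Sigma$ by automorphisms and fixing $\theta$. Then $\sum_{g\in P}g\gamma\notin\Q\Sigma_\theta$ for some $\gamma\in\Sigma$.
\end{lem}
\begin{proof} Suppose not. The subsystem $\Psi=\Sigma\cap\Q\Sigma_\theta$ is parabolic, so $\Z\Sigma\cap\Q\Psi=\Z\Psi$. Thus $\theta(\gamma)^{|P|}\in\theta(\Z\Psi)$ for all $\gamma\in\Sigma$. As $\theta$ has odd order,
\begin{equation}\label{image} \theta(\Z\Sigma)=\theta(\Z\Psi).\end{equation}

Recall the description of a character of order $m$ of an irreducible root lattice by Kac coordinates. Up to conjugacy, it is given by coprime integers $a_i\geq0$ on the nodes of the extended Dynkin diagram, with $\sum n_ia_i=m$, where the $n_i$ are the marks. The nodes with $a_i=0$ form a base for the roots in its kernel. If these roots have full rank, then $m$ is one of the marks.

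By definition $\Sigma_\theta$ has full rank in $\Psi$, and by hypothesis $\Psi$ has no component $E_8$. So the only odd marks of $\Psi$ are $1$ and $3$, and $\theta^3$ is trivial on $\Z\Psi$. By (\ref{image}), $\theta^3=1$. On each component of $\Sigma$ the character $\theta$ is non-trivial, and so $\sum n_ia_i=3$. A single node of mark $3$ would give a kernel of full rank, which is excluded. Hence some node of mark $1$ has $a_i>0$. The other nodes form a base of the component, so $\Sigma_\theta$ is parabolic. Then $\Psi=\Sigma_\theta$, and (\ref{image}) gives $\theta=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lie}] Let $S$ be a $kD$-source of $M$. We must show that $S\in\mc A(D)$.

\emph{Step 1: making the action of $D$ algebraic.} We use restriction of scalars, as Ruhstorfer does in \cite{ruhstorfer}. Write $q=p^a$, and let $\mb X_1$ be the restriction of scalars of $\mb X$ to $\F_p$. This is a product of $a$ copies of $\mb X$, permuted cyclically by its Frobenius endomorphism, which we now call $F$. Its group of fixed points $X_1$ is the original finite simply connected group, so $X$ is a central quotient of $X_1$. By Steinberg's description of automorphisms \cite[Theorem 2.5.1]{gls}, the automorphisms of the algebraic group $\mb X_1$ that commute with $F$ correspond bijectively to the non-exceptional automorphisms of $X/Z(X)$; field automorphisms arise from cyclic shifts of the factors. So $D$ acts on $\mb X_1$, and there is a natural surjection $X_1\rtimes D\to G$. Let $J$ be its kernel.

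Let $\mb T_0$ be the abstract maximal torus of $\mb X_1$, that is, a Borel subgroup modulo its unipotent radical. Both $F$ and $D$ act on it, with inner automorphisms acting trivially. Let $\mb Z$ be the odd part of $Z(\mb X_1)$. Define $\mb H$ to be the central product of $\mb X_1$ and $\mb T_0$ amalgamating $\mb Z$, and put $\hat{\mb H}=\mb H\rtimes D$, with $F$ acting trivially on $D$. As $Z(\mb H)/Z^\circ(\mb H)$ is a $2$-group, semisimple elements of odd order in $\mb H^*$ have connected centralizers. Also $|H|=|X_1||T_0|$, and $H/X_1T_0\cong H^1(F,\mb Z)$ is cyclic.

An element of $J$ acts trivially on $X$, hence on $\mb X_1$, and hence on $\mb T_0$. So $J$ centralizes $\mb H$ and is normal in $\hat H$. It is nilpotent, being a central extension of a $2$-group. Put $O=O_2(J)\times O_2(T_0)$. This is a normal $2$-subgroup of $\hat H$ centralizing $\mb H$, and
\[ O\cap D=1,\qquad|\hat H:O|_2=|G|_2.\]

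\emph{Step 2: passing to $\hat H$.} Regard $U=M\res X$ as a $kX_1$-module. The simple $kH$-modules lying over $U$ are permuted transitively by $\Hom(H/X_1,k^\times)$, which has odd order. So one of them is $D$-stable, and it extends to a simple $k\hat H$-module $\hat M$. Since $T_0$ is central in $H$ and $H/X_1T_0$ is cyclic, $U$ has multiplicity one in $\hat M\res{X_1}$. The $U$-isotypic component is thus a summand of $\hat M\res{X_1D}$ extending $U$. As $D$ is a $2$-group this extension is unique, so it is $M$.

The group $O$ acts trivially on $\hat M$. Hence the inflation of $S$ to $OD$, which has vertex $OD$, is a summand of $\hat M\res{OD}$. So $OD$ lies in a defect group $\hat D$ of the block of $\hat M$. Now $\hat D\cap X_1$ is a defect group of a conjugate of the block of $U$, and so
\[ |\hat H:\hat D|_2\geq|X_1:\hat D\cap X_1|_2=|X:D\cap X|_2=|G:D|_2=|\hat H:OD|_2.\]
Therefore $\hat D=OD$, and the inflation of $S$ is a source of $\hat M$.

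\emph{Step 3: finding a stable parabolic subgroup.} Let $e_s^H$ be the series idempotent acting non-trivially on $\hat M$; it is $\hat H$-stable. For a pair $(\mb T,\theta)$ corresponding to $s$, let $\Sigma$ be the set of coroots of $\mb H$, so that $\Sigma_\theta$ is the root system of the connected group $C_{\mb H^*}(s)$. The pairs for which $\Sigma_\theta$ has an $F$-stable base correspond to the maximally split tori of this centralizer. They therefore form a single $H$-class, which is $\hat H$-stable. Fix such a pair, and let $P$ be a Sylow $2$-subgroup of its stabilizer in $\hat H$. By the Frattini argument, $\hat H=HP$.

Since $b$ is not isolated, $\Sigma_\theta$ does not span $\Q\Sigma$. As $F$ preserves $\Q\Sigma_\theta$ and permutes the components of $\Sigma$ transitively, Lemma \ref{roots} applies. Thus
\[ \Sigma'=\Big\{\gamma\in\Sigma:\sum_{g\in P}g\gamma\in\Q\Sigma_\theta\Big\}\]
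is a proper subset of $\Sigma$. It contains $\Sigma_\theta$, and it is $F$-stable because $F$ commutes with $P$. Let $v$ be a generic $P$-fixed rational weight orthogonal to $\Sigma_\theta$. Then $\Sigma'$ is exactly the set of coroots orthogonal to $v$. The condition $\langle v,\gamma\rangle\geq0$ defines a proper parabolic subgroup $\mb L\mb U$ of $\mb H$, where $\mb L\geq\mb T$ has coroots $\Sigma'$ and is $F$-stable. The group $P$ normalizes $\mb L$ and $\mb U$, and fixes the idempotent $e_s^L$ determined by $(\mb T,\theta)$. Moreover $C_{\mb H^*}(s)\leq\mb L^*$.

\emph{Step 4: conclusion.} Apply Proposition \ref{transfer} to $\hat M$, obtaining $Q$, $M'$ and $V$. By Step 2, $Q$ is conjugate to $OD$, so $O\leq Q$ and $Q/O\cong D$. By part (ii) of that proposition, $V$ can be taken to be an admissible $k(Q/O)$-module. The simple module $M'$ is a module for $\hat L/O$, and by Lemma \ref{defects}(iii) it lies in a block of that group with a defect group inside $Q/O$. Since $\mb L$ is proper, $L\cap X_1$ maps to a proper subgroup of $X/Z(X)$, so $c(\hat L/O)<c(G)$. By $(*)$, $M'\res{Q/O}$ is admissible, and hence so is $V\otimes M'\res{Q/O}$.

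Finally, $\hat M$ has vertex $Q$ and is a summand of $(V\otimes M'\res Q)\ind{\hat H}$. So a conjugate of the inflation of $S$ is a summand of $V\otimes M'\res Q$, and $S\in\mc A(D)$.
\end{proof}

This completes the proofs of Theorems \ref{main} and \ref{sources}.

\section{Source Algebras}

In this section $k$ is any algebraically closed field of characteristic $\ell>0$. Theorem \ref{puig} follows from Theorem \ref{sources} and the next result.

\begin{thm}\label{feitpuig} Let $D$ be an abelian $\ell$-group. Suppose that, for each quotient $\bar D$ of $D$, only finitely many $k\bar D$-modules are sources of simple modules in blocks with defect group $\bar D$. Then there are only finitely many source algebras of blocks with defect group $D$, up to isomorphism of interior $D$-algebras.
\end{thm}

The strategy of constructing a stable equivalence and then locating the simple modules by their sources is familiar; see for example \cite{cekl} and \cite{klty}. We construct the stable equivalences from the rigidity of separable algebras, together with the separable descent argument of Balmer \cite{balmer}. An algebra in a monoidal category is \emph{separable} if its multiplication has a bimodule section. The following lemma is the classical open-orbit argument of deformation theory.

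\begin{lem}\label{rigid} In a $k$-linear monoidal category with finite-dimensional morphism spaces, an object $Z$ has only finitely many structures of separable algebra, up to isomorphism.
\end{lem}
\begin{proof} The associative multiplications form a closed subvariety $\mc V$ of $\Hom(Z\otimes Z,Z)$, on which $\Aut(Z)$ acts. Let $\mu\in\mc V$ be unital and separable. We write morphisms as though $Z$ had elements; no factors are ever interchanged, so the formulae make sense in any monoidal category. Separability gives $\sum e'\otimes e''$ with $\sum e'e''=1$ and $\sum xe'\otimes e''=\sum e'\otimes e''x$. A tangent vector $f$ to $\mc V$ at $\mu$ satisfies
\[ xf(y,z)-f(xy,z)+f(x,yz)-f(x,y)z=0.\]
Put $g(x)=\sum e'f(e'',x)$. Then
\[ xg(y)-g(xy)+g(x)y=\sum e'\big(f(e''x,y)-f(e'',xy)+f(e'',x)y\big)=f(x,y),\]
so $f$ is tangent to the orbit of $\mu$. Orbits are smooth, so the closure of this orbit is an irreducible component of $\mc V$. There are finitely many components, and distinct orbits have distinct closures.
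\end{proof}

Put $R=kD$. For symmetric algebras $A$ and $C$, let $\mc S(A,C)$ be the category of finitely generated $(A,C)$-bimodules that are projective on each side, modulo maps factoring through projective bimodules. Idempotents split in this category, and tensor products of bimodules are well defined on such categories. By (S1), a source algebra with defect group $D$ is a separable algebra in the monoidal category $\mc S(R,R)$.

\begin{lem}\label{descent} Let $A$ and $A'$ be source algebras with defect group $D$ that are isomorphic as algebras in $\mc S(R,R)$. Then some $Y\in\mc S(A',A)$ induces a stable equivalence of Morita type, and satisfies $Y\cong A'$ in $\mc S(A',R)$.
\end{lem}
\begin{proof} Restriction gives a functor from $\mc S(A,C)$ to the category of modules in $\mc S(R,C)$ for the algebra $A$ of $\mc S(R,R)$. By adjunction it is fully faithful on objects of the form $A\otimes_RW$. By separability, every object on either side is a retract of one of these. Since idempotents split in $\mc S(A,C)$, the functor is an equivalence. The same holds for $A'$.

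We therefore have equivalences $\Phi_C:\mc S(A,C)\to\mc S(A',C)$. By construction they commute with tensoring on the right by bimodules, and $\Phi_R(A)\cong A'$. Put $Y=\Phi_A(A)$, so that $\Phi_C(W)\cong Y\otimes_AW$ for all $W$. Taking $C=R$ and $W=A$ gives the last assertion. If $Y'=\Phi_{A'}^{-1}(A')$, then $Y\otimes_AY'\cong A'$ in $\mc S(A',A')$, and by symmetry $Y'\otimes_{A'}Y\cong A$ in $\mc S(A,A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{feitpuig}] We use induction on $|D|$, the case $D=1$ being trivial. Let $A=ikGi$ be a source algebra with defect group $D\neq1$. By induction and Lemma \ref{local}, there is an integer $m$, depending only on $D$, with $\dim A(T)\leq m$ whenever $1\neq T\leq D$.

By (S2), an element of the basis $\mc B$ outside the regular $(D\times D)$-orbits is fixed by some $(\varphi(u),u)$, with $u\neq1$ and $\varphi\in E$. Since $\varphi$ is induced by a unit of $A$, this pair fixes exactly $\dim A(\langle u\rangle)$ basis elements. So the non-projective part of the $(R,R)$-bimodule $A$ is a permutation bimodule of dimension at most $m|D|^2$. There are thus finitely many possibilities for $A$ as an object of $\mc S(R,R)$, and by Lemma \ref{rigid} finitely many as an algebra in $\mc S(R,R)$.

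It remains to fix a source algebra $A'$, and to consider those $A$ that are isomorphic to it as algebras in $\mc S(R,R)$. For each of them choose $Y_A$ as in Lemma \ref{descent}. A simple $A$-module has the form $iM$, for a simple $kG$-module $M$. By (S1), $iM\mid A\otimes_RS$ for some indecomposable summand $S$ of $(iM)\res D$. Then $M\mid S\ind G$, so $S$ is a source of $M$ by Kn\"orr's theorem. Up to projective modules, $Y_A\otimes_AiM$ is a summand of $A'\otimes_RS$. By hypothesis there are finitely many possibilities for $S$. Hence there are finitely many possibilities for the set of images of the simple $A$-modules in the stable category of $A'$.

Suppose that $A_1$ and $A_2$ give the same set. Composing $Y_{A_1}$ with the inverse of $Y_{A_2}$, and removing projective summands, gives an $(A_2,A_1)$-bimodule $Y$. It induces a stable equivalence of Morita type sending simple modules to simple modules, and $Y\cong A_2$ in $\mc S(A_2,R)$. By Linckelmann's theorem \cite[Theorem 2.1]{lstable}, such a bimodule between indecomposable non-simple self-injective algebras induces a Morita equivalence.

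Each $A_j$ is indecomposable as an $(A_j,R)$-bimodule, because $A_j^D$ is local, and it is not projective. As $Y=Y\otimes_{A_1}A_1$, the $(A_2,R)$-bimodule $Y$ is indecomposable too. So $Y\cong A_2$ as $(A_2,R)$-bimodules, and not merely stably. Hence
\[ A_1\cong\End_{A_2}(Y)^{\mathrm{op}}\cong\End_{A_2}(A_2)^{\mathrm{op}}\cong A_2\]
as interior $D$-algebras, which proves the theorem.
\end{proof}

\end{document}
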